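# The price of not knowing the noise in nonparametric regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Irregular errors, such as one-sided errors, allow a regression function to be estimated much faster than Gaussian errors do. We determine how much of this gain survives when the error law is unknown, including the type and position of its irregularities. One estimator, which knows neither the error law nor the smoothness β, attains the known-noise minimax rate in every $L_q$ with no logarithmic loss, provided a complexity exponent of the noise is below $d/\beta$. This covers all log-concave laws and the usual laws with jumps, poles or cusps, and the threshold cannot be raised. Over the class of bounded densities with a given order α of irregularity we find the exact minimax rate, and the same estimator attains it. For $\alpha<2$, adaptation is free if and only if $\beta\le d$. Otherwise the price is polynomial, with a second transition at $\alpha=1/2$.

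## 1. Problem and results

We observe
$$Y_i=f(X_i)+\xi_i,\qquad i=1,\dots,n.$$
The $X_i$ are i.i.d. on $[0,1]^d$ with an unknown law μ whose density lies in $[1/M,M]$. The errors $\xi_i$ are i.i.d. with law $P$ and independent of the design. The function $f$ lies in the Hölder ball $\mathcal F=\{\|f\|_{C^\beta}\le L\}$, with $0<\beta\le\bar\beta$. Put $\gamma=d/\beta$.

For general $P$, the function $f$ is identified only up to a constant. For $1\le q<\infty$ we therefore define
$$\mathcal R_n(\hat f;P)=\sup_{f\in\mathcal F}\Big(\mathbb E\inf_{c\in\mathbb R}\|\hat f-f-c\|_q^q\Big)^{1/q},\qquad \mathcal R_n^*(P)=\inf_{\hat f}\mathcal R_n(\hat f;P).$$
Thus $\mathcal R_n^*(P)$ is the risk of an oracle who knows $P,\mu,\beta,L$.

### Previous results

For one-sided errors with $P(\xi\ge -t)\asymp t^a$, Hall and Van Keilegom [10] obtained the rate $n^{-\beta/(a\beta+1)}$ for known $a$ and $\beta\le2$. Jirak, Meister and Reiß [12] attained it adaptively in $(a,\beta)$, for $d=1$ and all $q$. These methods use local extremes, so they must be told that the information sits at an endpoint.

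Adaptation to a *regular* unknown law goes back to Stein [16] and Bickel [3]; see [19] for nonparametric regression. The ρ-estimators of Baraud, Birgé and Sart [1,2] handle irregular laws, but their risk bounds pay for approximating and selecting the error density. This cost can dominate. Learning a log-concave density costs $n^{-4/5}$ in squared Hellinger distance [13], whereas for a known density with a jump the regression problem costs only $n^{-\beta/(\beta+d)}$.

The strongest results that avoid this cost are parametric and assume symmetry:

- Compton and Valiant [8] match the known-noise rate, up to logarithms, for the centre of a mixture of symmetric log-concave laws. They also show that this is impossible over all symmetric unimodal laws.
- Wang and Gao [17] remove the logarithms for a class containing all symmetric log-concave laws.
- Compton and Schramm [7] treat linear regression with symmetric log-concave mixtures, up to logarithms.

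To my knowledge, neither the boundary of free adaptation nor the exact price beyond it was known in nonparametric regression.

### When adaptation is free

Let $P_t$ be the law of $\xi+t$, with density $p_t$ when it exists. Write
$$h^2(Q,Q')=\int(\sqrt{dQ}-\sqrt{dQ'})^2,\qquad H(t)=h^2(P,P_t).$$
We use three conditions, in which $\nu,a,\kappa>0$.

- **(T)** $P(|\xi|>y)\le My^{-\nu}$ for $y>0$.
- **(R)** $H(s)\le M(s/t)^aH(t)$ for $0<s\le t\le1$.
- **(C$_\kappa$)** For each $t\in(0,1]$, some partition of $\mathbb R$ into at most $Mt^{-\kappa}$ intervals $I$ satisfies $\sum_I(\sqrt{P(I)}-\sqrt{P_t(I)})^2\ge H(t)/M$.

Condition (R) holds whenever $H$ is comparable to a regularly varying function of positive index. The exponent κ measures how many intervals are needed to *detect a shift* of $P$. This can be far fewer than are needed to approximate $P$.

Let $\varepsilon_n(P)$ be the smallest positive solution of
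$$nH(\varepsilon)=\varepsilon^{-d/\beta}.$$

All theorems below concern the same estimator $\hat f_n$, which depends only on the data, $d$ and $\bar\beta$. Statements hold for large $n$. Constants depend only on $d,\beta,\bar\beta,L,q$ and the constants in the hypotheses.

**Theorem 1.**

(a) Under (T) and (R), $\mathcal R_n^*(P)\asymp\varepsilon_n(P)$.

(b) If also (C$_\kappa$) holds with $\kappa<d/\beta$, then $\mathcal R_n(\hat f_n;P)\asymp\mathcal R_n^*(P)$.

(c) Let $d/\beta<\kappa\le1$. There is a family of laws satisfying (T), (R), (C$_\kappa$) with common constants on which $\mathcal R_n^*(P)\asymp n^{-1/(1+\gamma)}$, while every estimator has the polynomially larger risk
$$\sup_P\mathcal R_n(\hat f;P)\gtrsim n^{-\frac{2+\kappa}{(1+\kappa)(2+\gamma)}}.$$

**Proposition 2.**

(i) (T) and (R) imply (C$_{1+2/\nu}$).

(ii) Suppose (T) holds and the sets $\{p_t>\lambda p\}$, for $t,\lambda>0$, are unions of boundedly many intervals. Then (C$_\kappa$) holds for every $\kappa>0$.

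(iii) Every log-concave density satisfies (T), (R) and the hypothesis of (ii).

So for $\beta<d$, adaptation is free for every law with (R) and all moments, however many singularities it has. For log-concave laws it is free for every β.

The condition on level sets in (ii) also holds for every density defined piecewise by finitely many formulas in arithmetic operations, powers, exp and log. This follows from the o-minimality of the real exponential field [18]. For example, the classical formulas for $H$ [11] give the following optimal rates, all attained by $\hat f_n$.

| Noise | Rate |
|---|---|
| Gaussian, Laplace, Cauchy, gamma of shape $a>2$ | $n^{-\beta/(2\beta+d)}$ |
| triangular, gamma of shape 2 | $(n\log n)^{-\beta/(2\beta+d)}$ |
| gamma or Weibull of shape $a<2$ | $n^{-\beta/(a\beta+d)}$ |
| uniform, or a uniform–Gaussian mixture | $n^{-\beta/(\beta+d)}$ |

### The exact price

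For $0<\alpha\le2$, let $\mathcal P_\alpha$ be the set of densities $p\le M$ supported in $[-1,0]$ such that
$$\|p-p_t\|_2^2\ge t^\alpha/M,\qquad H(t)\le Mt^\alpha\qquad(0<t\le1).$$
Here $M$ is a sufficiently large constant. Since $\|p-p_t\|_2^2\le4MH(t)$, both quantities are of order $t^\alpha$. By Theorem 1(a), every member has $\mathcal R_n^*(P)\asymp n^{-\beta/(\alpha\beta+d)}$.

**Theorem 3.** We have
$$\inf_{\hat f}\sup_{P\in\mathcal P_\alpha}\mathcal R_n(\hat f;P)\asymp\sup_{P\in\mathcal P_\alpha}\mathcal R_n(\hat f_n;P)\asymp r_n,$$
where
$$r_n=\begin{cases}n^{-\beta/(\alpha\beta+d)},&\beta\le d,\\ n^{-3\beta/((1+\alpha)(2\beta+d))},&\beta>d,\ \alpha>1/2,\\ (n^2\log n)^{-\beta/(2\beta+d)},&\beta>d,\ \alpha=1/2,\\ n^{-2\beta/((1+2\alpha)\beta+d)},&\beta>d,\ \alpha<1/2.\end{cases}$$

For $d=1$, $\beta=2$, $\alpha=1$, the rate is $n^{-2/3}$ with known noise and $n^{-3/5}$ with unknown noise. The Gaussian rate is $n^{-2/5}$.

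The last theorem needs none of the three conditions.

**Theorem 4.** Suppose $P([-M,M])\ge1/2$.

(a) $\mathcal R_n(\hat f_n;P)\lesssim n^{-\beta/(2\beta+d)}$.

(b) Suppose also that $\xi\le0$ and $P(\xi\ge-t)\ge t^a/M$ for $0<t\le1$. Then $\mathcal R_n(\hat f_n;P)\lesssim e_n:=n^{-\beta/((a\wedge2)\beta+d)}$. Moreover, $\check f=\hat f_n+\max_i(Y_i-\hat f_n(X_i))$ recovers the level: with probability tending to one,
$$\|\check f-f\|_\infty\le(e_n+n^{-1/a})\log^Cn.$$

For $a>2$ this is polynomially faster than the rate of [12]. There is no conflict, because [12] lets the error law vary with the design point, which we do not.

The estimator uses exhaustive search, and no computational claim is made. The boundary case $\kappa=d/\beta$ of Theorem 1 is left open in general.

### Method

We reject a candidate function if its residuals have different laws on two regions of the design space. This idea appears in [6,7], and estimation by tests is due to Le Cam and Birgé [4]. Three further ingredients give the sharp rates:

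- A minimisation over small shifts makes the tests valid under approximation bias for *every* noise law.
- Local thresholds give all $L_q$ losses without logarithms.
- The test functions are learned recursively from residuals.

## 2. The estimator

Set $\hat f_n=0$ for $n<100$. Otherwise let
$$N=\lceil e^{\log^2n}\rceil,\qquad \mathbb D=N^{-1}\mathbb Z\cap[-N,N].$$
Split the sample into blocks of sizes $m=\lfloor n/3\rfloor$, $m$ and $n-2m$. For $|\psi|\le1/2$ and laws $Q,Q'$, write $Q\psi=\int\psi\,dQ$ and define the *gain*
$$G_\lambda(\psi;Q,Q')=Q\psi-Q'\psi-\lambda(Q\psi^2+Q'\psi^2).$$
A *dictionary* is a finite list of $N$-Lipschitz functions $\psi:\mathbb R\to[-\frac12,\frac12]$ with weights $\pi(\psi)$ such that $\sum e^{-\pi(\psi)}\le1$.

**Step 1: pilot.** Compute $\tilde f=\hat f_m$ from the first block.

**Step 2: dictionary.** Let $\hat Q$ be the empirical law of the residuals $R_i=Y_i-\tilde f(X_i)$ of the second block, and $\hat Q_t$ its shift by $t$. Fix an even Schwartz function $k$ whose Fourier transform satisfies $1_{[-1/2,1/2]}\le\hat k\le1_{[-1,1]}$. Put $k_b=k(\cdot/b)/b$ and $\tilde p_b=k_b*\hat Q$. The dictionary has three parts.

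- **(D1)** The set $\Psi_0$ of continuous piecewise linear functions that are constant near $\pm\infty$, have $r\ge1$ knots in $\mathbb D$, and have values at the knots in $\mathbb D\cap[-\frac12,\frac12]$. The weight is $5r\log N$.
- **(D2)** For each $t\in\mathbb D\cap(0,1]$, a maximiser $\hat\psi_t$ over $\Psi_0$ of $G_6(\psi;\hat Q_t,\hat Q)-30\pi(\psi)/m$. It is listed anew with weight $5\log N$.
- **(D3)** Those functions $z\sum_{0\le i<J}2^{3i/2}\tilde p'_{2^ib}$ that are $N$-Lipschitz and bounded by $1/2$. Here $z\in\mathbb D$, $b\in[1/N,1]$ is a power of two, and $1\le J\le\log_2N$. The weight is $5\log N$.

There are at most $(6N^3)^r$ functions with $r$ knots in (D1), and at most $N^4$ functions in (D2) and (D3) together. So the weights are admissible.

**Step 3: tests on the third block.** A test consists of:

- a function ψ in the dictionary and an offset $o\in\mathbb D$;
- a level $l$ with $2^{ld}\le n^2$;
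- disjoint sets $A,B$, each a union of $k\ge1$ dyadic cubes of side $2^{-l}$.

Let $r$ be the smaller of the numbers of design points in $A$ and in $B$. Let $A',B'$ index the first $r$ points in each. For a candidate $g$, put $R_i^g=Y_i-g(X_i)+o$ and
$$S(u,v)=\sum_{i\in A'}\log(1+\psi(R_i^g+u))+\sum_{i\in B'}\log(1-\psi(R_i^g+v)).$$
We say that $g$ *passes with tolerance* δ if, for every test,
$$\min_{|u|,|v|\le\delta}S(u,v)\le x:=\pi(\psi)+2k\log(e2^{ld}/k)+4\log N.\tag{1}$$

**Step 4: selection.** Let $D$ be the number of monomials of degree at most $\bar\beta$ in $d$ variables. Let $\mathcal S(j,\delta)$ consist of the functions that, on each dyadic cube of side $2^{-j}$ rescaled to $[0,1]^d$, are polynomials of degree at most $\bar\beta$ with coefficients in $(\delta/D)\mathbb Z\cap[-n,n]$.

For $0<s\le\bar\beta$, consider the pairs $(j,\delta)$ with δ a power of two and
$$n^{1/(2\bar\beta+d+1)}\le2^j\le n^{1/d},\qquad2^{-js}\le\delta\le1.$$
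An *$s$-certificate* is a family $g_{j,\delta}\in\mathcal S(j,\delta)$ indexed by these pairs, such that each $g_{j,\delta}$ passes with tolerance δ and $\|g_{j,\delta}-g_{j',\delta'}\|_\infty\le\delta+\delta'$.

The index sets are finite and increase with $s$. Choose a certificate with the largest index set, and let $\hat f_n$ be one of its members with the smallest δ. If there is no certificate, put $\hat f_n=0$.

## 3. From good test functions to risk bounds

We write "w.o.p." (with overwhelming probability) for events whose complement has probability at most $Ce^{-c\log^2n}$. Since $\|\hat f_n\|_\infty\lesssim n$, it suffices to prove the upper bounds w.o.p.

Fix a constant $\eta\in(0,1/8]$. We say that ψ *resolves $t>0$ with gain Γ* if, for some $|\tau|\le n^2$,
$$G_2(\psi;P_{\tau+u},P_{\tau+v})\ge\Gamma\quad\text{whenever }|u-t|\le\eta t,\ |v|\le\eta t.$$

**Proposition 5.** Run Steps 3 and 4 with a fixed dictionary. Suppose
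$$\varepsilon\lesssim n^{-1/(2+\gamma)},\qquad K:=\varepsilon^{-\gamma}\le n/\log^3n,\qquad\log^2n\le\ell\le K.$$
Let Λ be nondecreasing, with $\Lambda(t)\gtrsim\min\{(t/\varepsilon)^a,\log^3n\}$ for $t\ge\varepsilon$. Suppose that, for a constant $C_0$, each $t\in\mathbb D\cap[C_0\varepsilon,n^2]$ is resolved with gain $\gtrsim K\Lambda(t)/n$ by a function of weight $\lesssim\ell$.

Let $w\ge0$ be nondecreasing with $w(\varepsilon)=1$ and $w(2t)\lesssim w(t)$. Then w.o.p. there is $c$ with $|c|\lesssim n$ and
$$\int w(|f-\hat f_n-c|)\lesssim1+\frac{\ell\log n}{K}\sup\Big\{\frac{w(t)}{\Lambda(t)}:t\ge\varepsilon,\ \Lambda(t)\le C\ell\Big\}.\tag{2}$$
If $\ell=\log^2n$, then w.o.p., for some such $c$,
$$\|f-\hat f_n-c\|_q\lesssim\varepsilon,\qquad\|f-\hat f_n-c\|_\infty\lesssim\varepsilon\log^{2/a}n.\tag{3}$$

*Proof.* Condition on the design of the third block.

**Validity.** Fix $g$ with $\|f-g\|_\infty\le\delta$, and fix a test with $r\ge1$. Put $\Delta_i=(f-g)(X_i)$ and $F(u)=\mathbb E\psi(\xi+o+u)$. Then
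$$\log\mathbb Ee^{S(u,v)}\le\sum_{i\in A'}F(\Delta_i+u)-\sum_{i\in B'}F(\Delta_i+v).$$
Average the right side over $u$ in the list $(\Delta_i)_{i\in B'}$ and $v$ in the list $(\Delta_i)_{i\in A'}$. The average is exactly zero. Hence some $|u|,|v|\le\delta$, not depending on the errors, give $\mathbb Ee^{S(u,v)}\le1$. By Markov's inequality, (1) fails with probability at most $e^{-x}$. Summing over all tests, $g$ passes except with probability at most $1/N$.

Let $s_0=\beta-C/\log n$ with $C$ large. All admissible $j$ are of order $\log n$. Taylor expansion and rounding therefore give deterministic $f_{j,\delta}\in\mathcal S(j,\delta)$ with $\|f-f_{j,\delta}\|_\infty\le\delta$ whenever $\delta\ge2^{-js_0}$. W.o.p. these form an $s_0$-certificate.

Fix $j=\lfloor\beta^{-1}\log_2(1/\varepsilon)\rfloor$ and the smallest admissible $\delta\ge2^{-js_0}$. This $j$ is admissible, $2^{jd}\asymp K$, and $\delta\asymp\varepsilon$. The selected certificate has a member $g=g_{j,\delta}$, and $\|\hat f_n-g\|_\infty\le2\delta$. It remains to bound
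$$V=f_{j,\delta}-g.$$

For a level-$j$ cube $Z$, write $m_Z(c)=\sup_Z|V-c|$. By equivalence of norms on polynomials, there is $l=j+O(1)$ such that, for every $c$, the oscillation of $V$ on each level-$l$ subcube of $Z$ is at most $\eta\,m_Z(c)/200$. By Chernoff's bound, w.o.p. each level-$l$ cube contains $\gtrsim n/K$ design points. We assume this from now on.

**Power.** Let $C_1$ be a large constant. A *configuration* of type $(T,k)$, where $T$ is a power of two with $C_1\varepsilon/2\le T\lesssim n$ and $1\le k\le2^{jd}$, consists of:

- numbers $c,c'\in\mathbb D$ with $T/2\le|c'-c|\le3T$;
- sets $A,B$, each a union of $k$ level-$l$ cubes;
- the restriction of some $g\in\mathcal S(j,\delta)$ to the level-$j$ parents of these cubes.

We require $|V-c|\le6T$ on the parents, $|V-c'|\le\eta T/8$ on $A$, and $|V-c|\le\eta T/8$ on $B$. In particular $A$ and $B$ are disjoint. Counting coefficients, the number of configurations of type $(T,k)$ is at most
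$$N^C(CK/k)^{2k}(CT/\varepsilon)^{Ck}.$$

Fix a configuration with $c'>c$; if $c'<c$, exchange the roles of $(A,c')$ and $(B,c)$. Take ψ resolving $t=c'-c$, and $o\in\mathbb D$ within $1/N$ of $\tau-c$. For $|u|,|v|\le\delta$, the arguments of ψ in $S(u,v)$ are the errors shifted by approximately $\tau+t$ on $A$ and τ on $B$. The discrepancy is at most $\eta T/8+2\delta+1/N\le\eta t$, if $C_1$ is large.

Since $(1+y)^{-1}\le1-y+2y^2$ for $|y|\le1/2$, and $r\gtrsim kn/K$,
$$\mathbb Ee^{-S(u,v)}\le e^{-k\Lambda(T/2)/C}.$$
The function $S$ is $O(nN)$-Lipschitz, so its minimum is determined up to $O(1)$ by $O(n^2N^2)$ fixed values of $(u,v)$. Apply Markov's inequality and a union bound. W.o.p., every configuration coming from a passing $g$ satisfies
$$k\Lambda(T/2)\lesssim\ell+k\log(CK/k)+k\log(T/\varepsilon).$$
The constants here do not depend on $C_1$. Since $\log(T/\varepsilon)\lesssim\log n$, the last term can be absorbed on the left when $C_1$ and $n$ are large. Using also $k\ge1$ and $\log K\le\ell$, we obtain
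$$k\lesssim Ke^{-\Lambda(T/2)/C}+\frac{\ell}{\Lambda(T/2)},\qquad\Lambda(T/2)\lesssim\ell.\tag{4}$$

**Geometry.** Let $T_0$ be the smallest power of two, at least $C_1\varepsilon$, such that for some real $c_0$ at least half of the cubes $Z$ have $m_Z(c_0)\le T_0$. Pick one point in each such cube, and sort the values of $V$ at these points into bins of length $\eta T_0/100$. With $\rho=\eta/500$, the fullest bin yields $c\in\mathbb D$ and at least $\rho2^{jd}$ *reference cubes*. Each has $m_Z(c)\le3T_0$ and a subcube on which $|V-c|\le\eta T_0/16$.

For $T=T_0/2,T_0,2T_0,\dots$, let $n_T$ count the cubes with $T<m_Z(c)\le2T$. Suppose $n_T>0$. In each such cube pick a point where $|V-c|>T$, and use bins of length $\eta T/100$. This yields $c'\in\mathbb D$ with $T/2\le|c'-c|\le3T$, and $k=\lceil\rho n_T\rceil$ subcubes on which $|V-c'|\le\eta T/8$. Together with $k$ reference subcubes they form a configuration. So (4) holds with $n_T$ in place of $k$.

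There are $O(\log n)$ relevant values of $T$, and $\ell\le K$. The lower bound on Λ therefore gives $\sum_Tn_T\le2^{jd}/2$ when $C_1$ and $n$ are large. Thus at least half of the cubes have $m_Z(c)\le T_0/2$. By minimality, $T_0<2C_1\varepsilon$. Consequently
$$\int w(|f-\hat f_n-c|)\lesssim1+K^{-1}\sum_Tn_Tw(T).$$
Since $w$ grows at most polynomially, (4) gives (2).

If $\ell=\log^2n$, then $\Lambda(t)\lesssim\ell$ forces $t\lesssim\varepsilon\log^{2/a}n$. With (4), this gives the supremum bound in (3). The $L_q$ bound follows from (2) with $w(t)=(t/\varepsilon)^q$, because $K$ is at least a positive power of $n$. ∎

### Proof of Theorem 4

Let $n^{-1/\gamma}\le t\le n^2$. By the pigeonhole principle, some interval $[y-t/8,y+t/8]$ with $|y|\le M$ has mass $\gtrsim t\wedge1$. Take $\psi\in\Psi_0$ rising from $0$ to $z$ between two knots in $[y+t/4,y+3t/4]$. For $u\ge7t/8$ and $v\le t/8$,
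$$G_2(\psi;P_u,P_v)\ge cz(t\wedge1)-4z^2.$$
Taking $z$ to be a small multiple of $t\wedge1$ shows that
$$\text{a function of weight }10\log N\text{ resolves }t\text{ with gain}\gtrsim(t\wedge1)^2.\tag{5}$$
Apply Proposition 5 with $\varepsilon=n^{-1/(2+\gamma)}$ and $\Lambda(t)=((t\wedge1)/\varepsilon)^2$. This proves (a).

For (b) with $a\le2$, let ψ rise from $0$ to approximately $1/4$ inside $[t/4,t/2]$. Then $\psi(\xi+v)=0$ and $\psi-2\psi^2\ge0$. So the gain is $\gtrsim P(\xi\ge-t/4)\gtrsim(t\wedge1)^a$. Apply Proposition 5 with $\varepsilon=e_n$ and $\Lambda(t)=((t\wedge1)/\varepsilon)^a$. For $a>2$, use the proof of (a).

Finally, for any $c$,
$$\|\check f-f\|_\infty\le2\|f-\hat f_n-c\|_\infty+|\max_i\xi_i|.$$
Use (3), and the fact that $|\max_i\xi_i|\lesssim(\log^2n/n)^{1/a}$ w.o.p. ∎

## 4. Upper bounds in Theorem 1

Put $\bar H(t)=\sup_{|s|\le t}H(s)$. The triangle inequality gives $\bar H(2t)\le4\bar H(t)$. Since total variation is at most $h$,
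$$P((y-t,y])=P((-\infty,y])-P_t((-\infty,y])\le\sqrt{H(t)}.\tag{6}$$
Under (T), this gives $H(t)\gtrsim(t\wedge1)^2$. Under (R), $H(t)\asymp\bar H(t)\lesssim t^a$ for $t\le1$, so $P$ has a density and $H$ is continuous.

Hence $\varepsilon=\varepsilon_n(P)$ exists, and $n^{-1/(a+\gamma)}\lesssim\varepsilon\lesssim n^{-1/(2+\gamma)}$. Also $K/n=H(\varepsilon)$ is polynomially small, and (R) gives $\varepsilon_m(P)\asymp\varepsilon$.

**Lemma 6.** For $|\psi|\le1/2$,
$$G_\lambda(\psi;\tilde Q,\tilde Q')\ge G_{2\lambda+1}(\psi;Q,Q')-\tfrac{\lambda+3}2\big(h^2(Q,\tilde Q)+h^2(Q',\tilde Q')\big).$$

*Proof.* Write $h=h(Q,\tilde Q)$ and expand $\sqrt{d\tilde Q}$ around $\sqrt{dQ}$. This gives $\tilde Q\psi^2\le2Q\psi^2+h^2/2$ and
$$|\tilde Q\psi-Q\psi|\le2h\sqrt{Q\psi^2}+h^2/2\le Q\psi^2+3h^2/2.$$
The same bounds hold for the primed pair. ∎

**Lemma 7.** Assume (T), (R), (C$_\kappa$). For $\varepsilon\le t\le1$ and $|\tau|\le n^2$, some $\psi^*\in\Psi_0$ satisfies
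$$\pi(\psi^*)\lesssim t^{-\kappa}\log^2n,\qquad G_{15}(\psi^*;P_{\tau+t},P_\tau)\gtrsim H(t).$$
If η is a small enough constant, $\psi^*$ resolves $t$ with gain $\gtrsim H(t)$.

*Proof.* On each interval $I$ of the partition in (C$_\kappa$), set
$$\psi=\frac{P_t(I)-P(I)}{30(P_t(I)+P(I))},$$
with $0/0=0$. Then
$$G_{15}(\psi;P_t,P)=\frac1{60}\sum_I\frac{(P_t(I)-P(I))^2}{P_t(I)+P(I)}\ge\frac{H(t)}{60M}.$$
Translate ψ by τ, round its values to $\mathbb D$, and interpolate linearly on $\mathbb D$. The result has $O(t^{-\kappa})$ knots. It differs from the translate by at most $1/N$, except on $O(t^{-\kappa})$ intervals of length $2/N$ and outside $[-N,N]$. By (6), (R) and (T), the change in gain is smaller than every power of $1/n$. It is thus negligible compared with $H(t)$.

The last assertion follows from Lemma 6 and $\bar H(\eta t)\lesssim\eta^aH(t)$. ∎

**Known noise.** By Proposition 2(i), proved in Section 7, (C$_\kappa$) holds for some κ. Knowing $P$, form a dictionary with one function for each $t\in\mathbb D\cap[\varepsilon,n^2]$, each of weight $3\log N$. Take it from Lemma 7 if $t\le1$, and from (5) if $t>1$. Proposition 5 with $\Lambda=\bar H/\bar H(\varepsilon)$ and $\ell=\log^2n$ gives $\mathcal R_n^*(P)\lesssim\varepsilon$.

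**Unknown noise.** Let $\kappa<\gamma$. Using only (D1), Lemma 7 and (5) let us apply Proposition 5 with
$$\ell=\varepsilon^{-\kappa}\log^2n,\qquad w=\Lambda=\bar H/\bar H(\varepsilon).$$
The right side of (2) is then bounded. Apply this conclusion at sample size $m$, that is, to the pilot. W.o.p. there is $|\tau|\le n^2$ such that the law $Q$ of a second-block residual, given the first block, satisfies
$$h^2(Q,P_\tau)\le\int H(f-\tilde f-\tau)\,d\mu\lesssim H(\varepsilon).\tag{7}$$
The first inequality is convexity of $h^2$. Condition on such a first block.

We now show that the functions in (D2), which have small weight, resolve the required shifts. For $R\sim Q$, let
$$W=\psi^2(R+t)+\psi^2(R),\qquad Z=\psi(R+t)-\psi(R)-6W.$$
Then $|Z|\le4$ and $Z^2\le40W$. By Bernstein's inequality, the mean of $m$ copies of $Z$ is within $\mathbb EW+30x/m$ of $\mathbb EZ$, except with probability $2e^{-x}$. Take $x=\pi(\psi)+4\log N$. W.o.p., for all $\psi\in\Psi_0$ and $t\in\mathbb D\cap(0,1]$,
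$$G_7(\psi;Q_t,Q)-\frac{30x}m\le G_6(\psi;\hat Q_t,\hat Q)\le G_5(\psi;Q_t,Q)+\frac{30x}m.$$
For $t\ge\varepsilon$, compare $\hat\psi_t$ with the function $\psi^*$ of Lemma 7:
$$G_5(\hat\psi_t;Q_t,Q)\ge G_7(\psi^*;Q_t,Q)-C\varepsilon^{-\kappa}\log^2n/n.$$
The last term is $O(K/n)=O(H(\varepsilon))$. Apply Lemma 6 on both sides and use (7). For $|u-t|,|v|\le\eta t$,
$$G_2(\hat\psi_t;P_{\tau+u},P_{\tau+v})\ge cH(t)-CH(\varepsilon)-C\bar H(\eta t).$$
By (R), this is $\gtrsim H(t)$ for $C_0\varepsilon\le t\le1$, if $C_0$ is large and η is small. For $t>1$ use (5). Proposition 5 now applies with $\ell=\log^2n$, and gives $\mathcal R_n(\hat f_n;P)\lesssim\varepsilon$. ∎

## 5. Upper bound in Theorem 3

Let $P\in\mathcal P_\alpha$ and $\varepsilon=r_n$, and assume without loss of generality that $q\ge2$. In all cases $n^{-1/(\alpha+\gamma)}\le\varepsilon\le n^{-1/(2+\gamma)}$. In particular $n\varepsilon^\alpha\ge\varepsilon^{-\gamma}$, which is at least a positive power of $n$. We show that each step of the recursion improves on its pilot.

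### Spectral bounds

Let $\hat p$ be the characteristic function of $P$. By Plancherel's identity,
$$\int|\hat p(\omega)|^2\sin^2(\omega t/2)\,d\omega\asymp t^\alpha\qquad(0<t\le1).$$
Averaging over $t\in[0,2/\Omega]$ gives $\int_{|\omega|>\Omega}|\hat p|^2\lesssim\Omega^{-\alpha}$. For large Ω it follows that
$$\int_{|\omega|\le\Omega}\omega^2|\hat p|^2\asymp\Omega^{2-\alpha}.\tag{8}$$
For the upper bound take $t=1/\Omega$. For the lower bound take $t=C/\Omega$ with $C$ large, and subtract the tail.

### Learning a test function

Condition on the first block, and suppose $\|f-\tilde f-\tau\|_q\le A\varepsilon$, where $A\ge1$ and $A\varepsilon\lesssim n^{-1/(2+\gamma)}$. Necessarily $|\tau|\lesssim n$. The definition of resolving allows this translation, so take $\tau=0$.

A residual is then $R=\xi+U$, with $U$ independent of ξ and $\rho^2:=\mathbb EU^2\lesssim(A\varepsilon)^2$. Its density is at most $M$. Put
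$$\vartheta(b)=\min(1,nb^{1+\alpha}).$$
We claim that w.o.p. the following hold for all powers of two $b\in[4\max(\rho,\varepsilon),b_0]$, where $b_0$ is a small constant:
$$\frac{d}{du}P_u(-\tilde p_b')\gtrsim b^{\alpha-2}\quad\text{for }|u|\le b/2,\tag{9}$$
$$\|\tilde p_b'\|_2^2\lesssim b^{\alpha-2}/\vartheta(b),\qquad\vartheta(b)\|\tilde p_b'\|_\infty\lesssim1/b.\tag{10}$$

*Proof of (9).* The derivative is $m^{-1}\sum_i\chi(u-R_i)$, where $\chi(x)=-\int k_b''(y+x)p(y)\,dy$. Its mean is
$$\frac1{2\pi}\int\omega^2\hat k(b\omega)|\hat p(\omega)|^2\,\mathbb E\cos(\omega(u-U))\,d\omega.$$
For $|\omega|\le1/b$, the expected cosine is at least $1-\omega^2\mathbb E(u-U)^2/2\ge1/2$. By (8), the mean is $\gtrsim b^{\alpha-2}$.

Also $\|\chi\|_\infty\lesssim b^{-2}$ and $\mathbb E\chi(u-R)^2\le M\|\chi\|_2^2\lesssim b^{\alpha-4}$. By Bernstein's inequality, the probability of falling below half the mean is at most $e^{-cnb^\alpha}$. Since χ is $O(b^{-3})$-Lipschitz, a grid of polynomial size makes this uniform in $u$.

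*Proof of (10).* Since $|\mathbb Ee^{i\omega R}|\le|\hat p(\omega)|$,
$$\mathbb E\|\tilde p_b'\|_2^2\lesssim\int_{|\omega|\le1/b}\omega^2(|\hat p|^2+1/n)\lesssim b^{\alpha-2}+\frac1{nb^3}\asymp\frac{b^{\alpha-2}}{\vartheta(b)}.$$
We use Talagrand's inequality [5] in the following form. Let $\bar Z$ be the mean of $m$ i.i.d. centred elements of $L_2$ with norm at most $B$ and variance at most $\sigma^2$ in every unit direction. Then, with probability at least $1-e^{-x}$,
$$\|\bar Z\|_2\lesssim\mathbb E\|\bar Z\|_2+\sigma\sqrt{x/m}+Bx/m.$$
Here $B\lesssim b^{-3/2}$ and $\sigma^2\le M\|k_b'\|_1^2\lesssim b^{-2}$. With $x=\log^2n$, the two deviation terms are of order
$$\frac{\log n}{b\sqrt n}+\frac{\log^2n}{nb^{3/2}}.\tag{11}$$
Their squares are $O(b^{\alpha-2})$ and $O(1/(nb^3))$ respectively. This proves the first bound.

W.o.p. every interval of length $b$ contains $O(nb+\log^2n)$ residuals; it suffices to check intervals starting at a residual. Hence $\|\tilde p_b'\|_\infty\lesssim b^{-1}(1+\log^2n/(nb))$. The second bound follows because $\vartheta(b)/(nb)\le n^{-\alpha/(1+\alpha)}$.

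Now let $\varepsilon\le t\le b/4$ and put $\psi=-ct\vartheta(b)\tilde p_b'$, with $c$ small and the coefficient rounded to $\mathbb D$. By (10), $|\psi|\le1/2$. Its Lipschitz constant is $O(b^{-3})$, so it belongs to (D3). By (9), (10) and $P_u\psi^2\le M\|\psi\|_2^2$, it resolves $t$ with gain
$$\gtrsim t^2I(b),\qquad I(b):=b^{\alpha-2}\vartheta(b).\tag{12}$$

### The critical case

Let $\alpha=1/2$, $\gamma<1$ and $b\le(\varepsilon n^{-2/3})^{1/2}$. Then (12) improves to $I(b)=n\log n$, as follows.

There are $J\asymp\log n$ scales $b_i=2^ib\le n^{-2/3}$, and $\vartheta(b_i)=nb_i^{3/2}$. Put $W=\sum_i\vartheta(b_i)\tilde p_{b_i}'$. By (9), the derivative of $u\mapsto P_u(-W)$ is $\gtrsim nJ$ for $|u|\le b/2$. By (10), $\|W\|_\infty\lesssim1/b$.

The multiplier $\sum_i\vartheta(b_i)\hat k(b_i\omega)$ is $\lesssim\min(1,n|\omega|^{-3/2})$ and vanishes for $|\omega|>1/b$. Thus
$$\mathbb E\|W\|_2^2\lesssim\int_{|\omega|\le1/b}\omega^2\min(1,n^2|\omega|^{-3})(|\hat p|^2+1/n)\lesssim nJ,$$
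because by (8) the range $|\omega|\le n^{2/3}$ and each further dyadic band contribute $O(n)$. The deviation terms (11), weighted by $\vartheta(b_i)$ and summed, are $o(\sqrt n)$. So $\|W\|_2^2\lesssim nJ$ w.o.p. The function $-ctW$, after rounding, lies in (D3) and has gain $\gtrsim t^2nJ$.

### The recursion

Let $b_*=n^{-1/(1+\alpha)}$ if $\gamma<1$ and $\alpha>1/2$, and let $b_*=\varepsilon$ otherwise. Then $b_*\ge\varepsilon$, and
$$n\varepsilon^2I(b)\gtrsim\varepsilon^{-\gamma}(b/b_*)^{\alpha-2}\qquad(b\ge b_*).\tag{13}$$
Outside the critical case, substituting $\varepsilon=r_n$ gives equality at $b=b_*$, and ϑ is nondecreasing. In the critical case, $n^2\varepsilon^2\log n=\varepsilon^{-\gamma}$, which handles $b\le(\varepsilon n^{-2/3})^{1/2}$. For larger $b$ we have $I(b)=\min(n,b^{-3/2})\ge n\log n\,(b/\varepsilon)^{-3/2}$.

Put $\varepsilon'=A^{1-\alpha/2}\varepsilon$. For $t$ between $\varepsilon'$ and a small constant, choose an admissible $b\ge\max(b_*,4t)$ with $b\asymp\max(b_*,A\varepsilon,t)$. Then $b/b_*\lesssim\max(A,t/\varepsilon)$. By (12) and (13), $n$ times the gain is at least a constant times
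$$\varepsilon^{-\gamma}(t/\varepsilon)^2\max(A,t/\varepsilon)^{\alpha-2}=\varepsilon^{-\gamma}\min\{(t/\varepsilon')^2,(t/\varepsilon)^\alpha\}\ge(\varepsilon')^{-\gamma}(t/\varepsilon')^\alpha.$$
Larger $t$ are resolved with constant gain by (5). Apply Proposition 5 at accuracy $\varepsilon'$, with $\ell=\log^2n$. W.o.p. the error of $\hat f_n$ is at most $CA^{1-\alpha/2}r_n$.

The restriction $A\varepsilon\lesssim n^{-1/(2+\gamma)}$ is harmless, since the pilot has that accuracy w.o.p. by the proof of Theorem 4(a). Also $r_m\asymp r_n$. So along the increasing sample sizes $n_i$ of the recursion, the errors are at most $A_ir_{n_i}$, where
$$\log A_{i+1}\le C+(1-\alpha/2)\log A_i.$$
Start at the first size exceeding $\sqrt n$, where trivially $\log A_0\lesssim\log n$. The number of remaining steps is of order $\log n$, so the final $A_i$ is bounded. The failure probabilities sum to at most $Ce^{-c\log^2n}$. ∎

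## 6. Lower bounds

### Reduction, and known noise

Divide $[0,1]^d$ into $\asymp K=\varepsilon^{-\gamma}$ equal cubes $Z$. In each, take a difference $\varphi_Z$ of two disjoint rescaled smooth bumps, weighted so that
$$\int\varphi_Z\,d\mu=0,\qquad|\varphi_Z|\le1,\qquad\int\varphi_Z^2\,d\mu\asymp1/K.$$
For small $c_1$, all functions $f_\theta=c_1\varepsilon\sum_Z\theta_Z\varphi_Z$ with $\theta_Z\in\{0,1\}$ lie in $\mathcal F$. Moreover $\inf_c\|g-c\|_q\gtrsim\sum_Z|\int g\varphi_Z\,d\mu|$ for every $g$.

Put any prior on $P$. By Assouad's argument, the maximal risk is $\gtrsim\varepsilon$ provided that changing one $\theta_Z$ changes the marginal law of the data by at most $1/2$ in total variation.

For known $P$ and $\varepsilon=\varepsilon_n(P)$, the squared Hellinger distance between such neighbours is $\lesssim(n/K)\bar H(c_1\varepsilon)\lesssim c_1^a$. This completes Theorem 1(a) and (b). It also gives the lower bound in Theorem 3 when $\beta\le d$ or $\alpha=2$.

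### A family of noise laws

Let $p^0$ be a density supported on $[-1,0]$, positive on $(-1,0)$, with $\sqrt{p^0}$ smooth on $\mathbb R$. It belongs to $\mathcal P_2$.

Fix $0<\kappa\le1$ and $1-\kappa<\alpha<2$. Let $e_{jl}$ be orthonormal, compactly supported $C^2$ wavelets. They have mean zero and satisfy [14]
$$\Big\|\sum c_{jl}e_{jl}'\Big\|_2^2\lesssim\sum4^jc_{jl}^2.\tag{14}$$
At each sufficiently large level $j$, select $\asymp2^{\kappa j}$ wavelets supported in $[-2/3,-1/3]$. For signs $\zeta_{jl}$, set
$$p=p^0+\sum_jg_j,\qquad g_j=\sigma_j\sum_l\zeta_{jl}e_{jl},\qquad\sigma_j=c2^{-j(\alpha+\kappa)/2}.$$
Since $\alpha+\kappa>1$, the series converges uniformly. For small $c$, $p$ is a density with $|p-p^0|\le p^0/2$, even if the $\zeta_{jl}$ range over $[-1,1]$.

**Lemma 8.** For all signs, $p\in\mathcal P_\alpha$ and (C$_\kappa$) holds, with common constants.

*Proof.* We have $\|g_j\|_2\asymp2^{-j\alpha/2}$, so
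$$\|p_t-p\|_2\lesssim t+\sum_j2^{-j\alpha/2}\min(1,2^jt)\lesssim t^{\alpha/2}.$$
Near the wavelets $p$ is bounded below, and elsewhere $p=p^0$. Hence $H(t)\lesssim t^\alpha$.

For small $t$, choose $j$ with $2^{-j}\asymp Bt$, where $B$ is a large constant. Let $F$ be the antiderivative of $g_j$ that vanishes outside the supports of its wavelets. Then $\|F\|_2\lesssim2^{-j}\|g_j\|_2$. For $0\le s\le t$,
$$\langle g_j,p_s\rangle=\|g_j\|_2^2-\langle F,(p^0)'\rangle+\langle g_j,p_s-p\rangle\ge\tfrac12\|g_j\|_2^2,$$
if $B$ is large and then $t$ is small. Therefore
$$\langle F,p_t-p\rangle=\int_0^t\langle g_j,p_s\rangle\,ds\ge t\|g_j\|_2^2/2.$$

Replace $F$ by its averages over a grid of intervals $I$ of length $t$. This changes $F$ by at most $t\|g_j\|_2$ in $L_2$, so for large $B$ the inner product remains at least $t\|g_j\|_2^2/4$. Only $O(t^{-\kappa})$ intervals meet the support of $F$. Summing over these, Cauchy–Schwarz gives
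$$\sum_I\frac{(P_t(I)-P(I))^2}t\gtrsim\frac{t^2\|g_j\|_2^4}{\|F\|_2^2}\gtrsim t^\alpha.$$
This proves $\|p_t-p\|_2^2\gtrsim t^\alpha$. As $p$ is bounded, it also proves (C$_\kappa$).

For $t$ bounded away from zero, both claims follow by splitting the line at a point $y$ with $P((y-t,y])\ge t/2$. ∎

### Indistinguishability

Give the signs independent uniform priors. Let $p^{J}$ be $p$ with the levels $j>J$ removed. Suppose we observe at most $n$ conditionally independent variables, each with density $p$ or $p^J$, and possibly some signs other than $\zeta_{jl}$. Then the posterior mean $\bar\zeta_{jl}$ of $\zeta_{jl}$ satisfies
$$\mathbb E\bar\zeta_{jl}^2\lesssim\min(1,n\sigma_j^2).\tag{15}$$
Indeed, by Jensen's inequality we may reveal all other signs. If $q_\pm$ are the two remaining joint densities, the second moment is
$$\frac12\int\frac{(q_+-q_-)^2}{q_++q_-}\le h^2(q_+,q_-)\lesssim n\sigma_j^2.$$

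Fix a cube $Z$ and all coordinates of θ except $\theta_Z=s$. Let $\mathbb P_s$ be the law of the data. Let $\tilde{\mathbb P}_s$ be the law obtained when the errors at design points in $Z$ are drawn from $p^J$ instead of $p$. The expected number of such points is $O(n/K)$.

**Fine levels.** Reveal the design, the signs of levels $j\le J$, and the errors outside $Z$. These have the same law in both models. Then reveal the errors inside $Z$ one at a time. Their predictive densities are $p^J+\sum_{j>J,l}\sigma_j\bar\zeta_{jl}e_{jl}$ in the first model and $p^J$ in the second. The chain rule, $\mathrm{KL}\le\chi^2$ and (15) give
$$\mathrm{KL}(\mathbb P_s\|\tilde{\mathbb P}_s)\lesssim\frac nK\sum_{j>J}2^{\kappa j}n\sigma_j^4\lesssim\frac{n^2}K2^{-J(2\alpha+\kappa)}.\tag{16}$$
A similar product of two sample sizes governs likelihood-free testing [9].

**Coarse levels.** Let $s$ vary in $[0,1]$, and condition on the set $\mathcal I$ of indices with $X_i\in Z$. Let $\tilde q$ be the joint density of the errors under $\tilde{\mathbb P}_s$. It is nonnegative and $C^2$ in the coordinates in $\mathcal I$, so its square root is locally Lipschitz in them. The score for $s$ is
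$$-c_1\varepsilon\sum_{i\in\mathcal I}\varphi_Z(X_i)\,\partial_i\log\tilde q(\xi_1,\dots,\xi_n).$$
Given $\mathcal I$, the variables $\varphi_Z(X_i)$ are independent, centred and independent of the errors. So all cross terms in the Fisher information vanish.

The factor $\partial_i\log\tilde q$ is the logarithmic derivative of the conditional density of $\xi_i$ given the other errors. That density is $p^0+\sum_{j\le J,l}\sigma_j\bar\zeta_{jl}e_{jl}$. By (14), its Fisher information is $\lesssim1+\sum_{j\le J,l}4^j\sigma_j^2\bar\zeta_{jl}^2$. Squared Hellinger distance is at most a quarter of the Fisher information integrated over $s\in[0,1]$. Using (15),
$$h^2(\tilde{\mathbb P}_0,\tilde{\mathbb P}_1)\lesssim n\varepsilon^{2+\gamma}\Big(1+\sum_{j\le J}2^{j(2-\alpha)}\min(1,n2^{-j(\alpha+\kappa)})\Big).\tag{17}$$

By Pinsker's inequality and the triangle inequality, it suffices to make (16) and (17) small. There are three cases.

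- **$2\alpha+\kappa>2$.** The sum in (17) is $O(n^{(2-\alpha)/(\alpha+\kappa)})$, uniformly in $J$. Take $J$ so large that (16) is small, and take
$$\varepsilon=c\,n^{-\frac{2+\kappa}{(\alpha+\kappa)(2+\gamma)}}.$$
With $\alpha=1$ this proves Theorem 1(c). With $\kappa=1$ it gives the case $1/2<\alpha<2$ of Theorem 3.
- **$\kappa=1$, $\alpha<1/2$.** Take $2^{-J}\asymp\varepsilon$. Both bounds are $O(n^2\varepsilon^{2\alpha+1+\gamma})$, which is small for $\varepsilon=cr_n$.
- **$\kappa=1$, $\alpha=1/2$.** With the same $J$, both bounds are $O(n^2\varepsilon^{2+\gamma}\log n)$, which is small for $\varepsilon=cr_n$.

This completes the proofs of Theorems 1 and 3. ∎

## 7. Proof of Proposition 2

(i) Cut $[-y,y]$, with $y\asymp Ct^{-2/\nu}$, into intervals of length $s=ct$, and add the two tails. Let $\bar p$ equal the average of $p$ on each bounded interval, and zero on the tails. On each bounded interval, $\int_I(\sqrt p-\sqrt{\bar p})^2$ is at most twice the squared $L_2(I)$ distance of $\sqrt p$ from its own average. Hence
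$$\|\sqrt p-\sqrt{\bar p}\|_2^2\le\frac1s\int_{-s}^sH(v)\,dv+P(|\xi|>y).$$
By (R), (T) and $H(t)\gtrsim t^2$, this is at most $H(t)/16$ for suitable $c$ and $C$. The same holds for $p_t$. By the triangle inequality, the partition retains at least $H(t)/4$. It has $O(t^{-1-2/\nu})$ intervals.

(ii) We quantise the likelihood ratio, as in [8,15]. Let $\varrho=(p_t-p)/(p_t+p)$, with $0/0=-1$. Cut the line at the endpoints of the sets $\{\varrho>\pm2^{-i}\}$, for all $i\ge1$ with $2^{-i}\ge ct/2$. This gives $O(\log(2/t))$ intervals. On each, either $|\varrho|\le ct$, or ϱ has constant sign and varies by at most a factor of two. For small $c$, therefore,
$$2\sum_I(\sqrt{P_t(I)}-\sqrt{P(I)})^2\ge\sum_I\frac{(P_t(I)-P(I))^2}{P_t(I)+P(I)}\ge\frac14\Big(\int\varrho^2(p_t+p)-2c^2t^2\Big)\gtrsim H(t).$$

(iii) A log-concave density has exponential tails, and its monotone likelihood ratio makes $\{p_t>\lambda p\}$ an interval. By Prékopa's theorem, the affinity $\mathcal A(t)=\int\sqrt{pp_t}=1-H(t)/2$ is log-concave, and $\mathcal A(0)=1$. For $s\le t$ with $\mathcal A(t)\ge1/2$,
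$$H(s)\le-2\log\mathcal A(s)\le-2(s/t)\log\mathcal A(t)\lesssim(s/t)H(t).$$
In particular $H(s)\lesssim s$. For the remaining $t\le1$ we have $H(t)\ge1$. So (R) holds with $a=1$. ∎
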